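# An entropy criterion for the well-posedness of path-dependent SDEs and linear parabolic path-dependent PDEs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study uniformly elliptic path-dependent SDEs and the associated linear path-dependent PDEs. Let $N(\varepsilon)$ be the number of digits of linear functionals of the path needed to determine the covariance within $\varepsilon$. We prove weak existence and uniqueness when $\int_0^1\sqrt{N(\varepsilon)}\,d\varepsilon<\infty$. The test is sharp: a bound $N(\varepsilon)=O(\varepsilon^{-2}|\log\varepsilon|^{-\beta})$ guarantees uniqueness if and only if $\beta>2$. For coefficients depending on $\mathrm x(t)$ and $\int_0^t\mathrm x\,dA$, we obtain well-posedness for every $A$ of bounded variation, in every dimension, under the modulus of continuity $|\log r|^{-\gamma}$ with $\gamma>1/2$. For $\gamma<1/2$ uniqueness can fail, even for a scalar equation with $A$ smooth and strictly increasing.

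**MSC2020 subject classifications:** 60H10, 35K65, 60J60.

## 1 Introduction

We consider the path-dependent SDE in $\mathbb R^d$

$$dX_t=\bar\mu_t(X)\,dt+\bar\sigma_t(X)\,dW_t,\qquad X_0=x_0,\tag{1.1}$$

whose covariance $\bar a=\bar\sigma\bar\sigma^\top$ is bounded and uniformly elliptic. We ask how regular $\bar a$ must be for the law of $X$ to be unique.

Without memory, continuity is enough, by the theorem of Stroock and Varadhan [18]. For delay equations with general dependence on the past, Kulik and Scheutzow [14] prove uniqueness when $\bar\sigma$ is Hölder continuous of order larger than $1/2$ in the uniform norm. Bouchard and Tan [5] study the intermediate class

$$(\bar\mu_t,\bar\sigma_t)(\mathrm x)=(\mu_t,\sigma_t)\big(\mathrm x(t),I_t(\mathrm x)\big),\qquad I_t(\mathrm x):=\int_{(0,t]}dA_s\,\mathrm x(s),\tag{1.2}$$

where $A$ is deterministic and of bounded variation. They also study the path-dependent PDE (PPDE)

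$$\partial_t\mathrm v+\bar\mu\cdot\partial_{\mathrm x}\mathrm v+\tfrac12\mathrm{Tr}[\bar a\,\partial^2_{\mathrm x}\mathrm v]+\bar\ell=0,\qquad \mathrm v(T,\cdot)=\bar g,\tag{1.3}$$

with derivatives in the sense of Dupire [9]. In dimension one, they obtain classical solutions and weak uniqueness by the parametrix method. They assume Hölder coefficients, two-sided power bounds on the local oscillation of $A$, and several inequalities between the exponents. This excludes, for instance, the Cantor function and any $A$ that is flat at one point.

When $A_t=t$, continuity of $\sigma$ suffices for uniqueness, see [7, 15, 17]. It is then natural to ask whether any condition on $A$ is needed, and whether the Stroock–Varadhan theorem holds for all equations of the form (1.2).

We answer these questions by a criterion for general equations (1.1). It is an entropy integral, of the form introduced by Dudley [8] for Gaussian processes (Theorem 2.4), and it is sharp up to and including the logarithmic endpoint (Theorem 2.5). For (1.2), no condition on $A$ is needed, and a logarithmic modulus of continuity suffices (Theorem 2.6). Continuity alone does not: the critical modulus is $|\log r|^{-1/2}$ (Theorem 2.7). As a by-product, we obtain a Stroock–Varadhan type theorem for degenerate diffusions, with no ellipticity or bracket condition (Theorem 2.8).

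The proof uses no estimate on a fundamental solution. We measure how well two solutions can be told apart from a noisy Gaussian observation, and apply a maximum principle in the precision matrix of the observation. To our knowledge this argument is new. The derivative formula from which it starts is a variant of de Bruijn's identity and of the entropy computations of [4].

Other earlier works are related. Weak uniqueness for non-degenerate SPDEs with Hölder coefficients is proved by different methods in [1, 12]. The square-root threshold has a discrete analogue for chains with complete connections [2, 3, 6, 13]. Our counterexamples pass a sign through infinitely many scales, as in [6, 16, 20], and one of their ingredients is a quantitative form of the singular transition laws of Fabes and Kenig [10].

Section 2 contains the statements and Section 3 the proofs. We write $|\cdot|$ for the Euclidean and Frobenius norms, $\|\cdot\|$ for the uniform norm, and $\mathbb S^d$ for the symmetric matrices. The letters $G,G',G_k$ denote standard Gaussian vectors, independent of everything else. The constant $C$ may change from line to line.

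## 2 Weak uniqueness for equations with linear memory

### 2.1 Notations and assumptions

Let $\Omega$ be the set of continuous paths $\mathrm x:[0,T]\to\mathbb R^d$ starting at $x_0$, and let $\Omega_R:=\{\mathrm x\in\Omega:\|\mathrm x-x_0\|\le R\}$.

**Assumption 2.1.** The maps $\bar\mu$ and $\bar\sigma$, with values in $\mathbb R^d$ and $\mathbb R^{d\times d}$, are bounded and progressively measurable. There are $0<\lambda\le\Lambda$ such that $\lambda\,\mathrm{Id}\le\bar a\le\Lambda\,\mathrm{Id}$.

A *memory* of rank $n$ is a function $\Gamma\in L^2([0,T];\mathbb R^{n\times d})$. If $\Gamma^1,\dots,\Gamma^n$ are its rows, its *size* is

$$\mathfrak s(\Gamma):=\sum_{i=1}^n\log\big(e+\|\Gamma^i\|_{L^2}\big)\ \ge n.$$

Up to a constant factor, this is the number of digits needed to write $\int\Gamma\,dW$ with unit precision. When $\Gamma$ has bounded variation, $Z^\Gamma_t(\mathrm x):=\int_0^t\Gamma_s\,d\mathrm x(s)$ is defined for every continuous path, by integration by parts.

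**Definition 2.2.** $N_R(\varepsilon)\in[1,\infty]$ is the infimum of $\mathfrak s(\Gamma)$ over the memories $\Gamma$ of bounded variation, of any rank $n$, such that, for all $t\le T$ and $\mathrm x,\mathrm x'\in\Omega_R$,

$$|Z^\Gamma_t(\mathrm x)-Z^\Gamma_t(\mathrm x')|\le\sqrt n\quad\Longrightarrow\quad|\bar a_t(\mathrm x)-\bar a_t(\mathrm x')|\le\varepsilon.$$

In (1.2), $A$ is right-continuous, of bounded variation, and takes values in $\mathbb R^{d'\times d}$. We set $a:=\sigma\sigma^\top$. As in [5], we use the change of variables

$$z_t(\mathrm x):=\big(\mathrm x(t),\,A_t\mathrm x(t)-I_t(\mathrm x)\big)=z_0(\mathrm x)+Z^{\Gamma^A}_t(\mathrm x),\qquad\Gamma^A_t:=\begin{pmatrix}\mathrm{Id}\\A_t\end{pmatrix}.\tag{2.1}$$

A non-decreasing function $\omega:\mathbb R_+\to\mathbb R_+$ is an *admissible modulus* if it satisfies Fernique's condition

$$\int_0^{1/2}\frac{\omega(r)}{r\sqrt{\log(1/r)}}\,dr<\infty.$$

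Equivalently,

$$\sum_{j\ge0}2^{j/2}\omega(r_j)<\infty,\qquad r_j:=\exp(-2^j).\tag{2.2}$$

Hölder and Dini moduli are admissible. So are $|\log r|^{-\gamma}$ for $\gamma>1/2$, and $|\log r|^{-1/2}(\log|\log r|)^{-\beta}$ for $\beta>1$.

**Example 2.3.** The memory need not have finite rank. Let $d=d'=1$ and

$$\bar a_t(\mathrm x)=c\Big(t,\mathrm x(t),\int_0^tK(t,s)\mathrm x(s)\,dA_s\Big),$$

where $c$ is $\alpha$-Hölder in space uniformly in $t$, and $K$ is Borel with $\sup_s\|K(\cdot,s)\|_{C^p([0,T])}<\infty$ for an integer $p\ge1$. Expand $K(\cdot,s)$ by Taylor's formula at $n$ equally spaced points. On $\Omega_R$, the integral is then determined within $Cn^{-p}$ by $pn$ integrals of the form (1.2). By (2.1), they are given by a memory of size at most $Cn\log n$. Hence

$$N_R(\varepsilon)\le C\varepsilon^{-1/(\alpha p)}\log(2/\varepsilon).$$

Theorem 2.4 below applies when $\alpha p>1/2$. If $K$ is smooth in $t$, it applies for every $\alpha>0$.

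### 2.2 Heuristic derivation of the criterion

This subsection is not used in the proofs. Suppose that the covariances of two solutions differ on average by a small number $\eta$. When seen through $N$ digits, their laws should be at distance at most of order $\eta\sqrt N$.

Write $\bar a=\sum_kf_k$, where $|f_k|\approx2^{-k}$ and $f_k$ depends on $N(2^{-k})$ digits. The means of $f_k$ under the two laws then differ by about $\eta\,2^{-k}\sqrt{N(2^{-k})}$. The discrepancy $\eta$ is thus fed back into the equation with the gain

$$\sum_k2^{-k}\sqrt{N(2^{-k})}\ \asymp\ \int_0^1\sqrt{N(\varepsilon)}\,d\varepsilon.$$

If the gain is finite, localization makes it smaller than one, which forces $\eta=0$.

The difficulty is that, in order to control one observation, we must evaluate $f_k$, and this requires a finer observation. The maximum principle of Proposition 3.1 controls all observations at once.

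### 2.3 Main results

**Theorem 2.4.** *Let Assumption 2.1 hold, and suppose that*

$$\int_0^1\sqrt{N_R(\varepsilon)}\,d\varepsilon<\infty\quad\text{for all }R>0.$$

*Then (1.1) has a weak solution, and it is unique in law.*

In particular, uniqueness holds if $N_R(\varepsilon)=O(\varepsilon^{-2}|\log\varepsilon|^{-\beta})$ for some $\beta>2$. It can fail for $\beta=2$.

**Theorem 2.5.** *There exist $T>0$ and a scalar equation (1.1), with $\bar\mu=0$ and $1/2\le\bar a\le3/2$, such that*

$$\sup_RN_R(\varepsilon)=O\big(\varepsilon^{-2}|\log\varepsilon|^{-2}\big)\quad\text{as }\varepsilon\to0,$$

*and which has two weak solutions with different laws.*

We turn to (1.2)–(1.3). When $A$ is continuous, consider the functionals $\phi(t,z_t(\mathrm x))$ on càdlàg paths, with $\phi\in C^{1,2}_b$. Their Dupire derivatives are

$$\partial_t\phi,\qquad(\Gamma^A_t)^\top\nabla\phi,\qquad(\Gamma^A_t)^\top\nabla^2\phi\,\Gamma^A_t.$$

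Let $\overline{\mathrm v}(s,\mathrm x)$ be the infimum of the values at $(s,\mathrm x)$ of those functionals which are supersolutions of (1.3) on $[s,T]$. This means that the left-hand side of the equation is non-positive and that the terminal value is at least $\bar g$. Define $\underline{\mathrm v}$ symmetrically, from subsolutions.

**Theorem 2.6.** *Let the coefficients be of the form (1.2), with $A$ any function of bounded variation, and let Assumption 2.1 hold. Suppose that, on each bounded set, $a_t$ has an admissible modulus of continuity that does not depend on $t$.*

*(i) The SDE has a unique weak solution from every initial time and every initial value of $(X,I)$.*

*(ii) Suppose also that $A,\mu,\sigma$ are continuous, and that $\bar\ell_t(\mathrm x)=\ell_t(\mathrm x(t),I_t(\mathrm x))$ and $\bar g(\mathrm x)=g(\mathrm x(T),I_T(\mathrm x))$, with $\ell,g$ bounded and continuous. Then $(X,I)$ is a strong Markov process with the Feller property, and*

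$$\underline{\mathrm v}(s,\mathrm x)=\overline{\mathrm v}(s,\mathrm x)=\mathbb E\Big[\int_s^T\ell_t(X_t,I_t)\,dt+g(X_T,I_T)\,\Big|\,X_s=\mathrm x(s),\ I_s=I_s(\mathrm x)\Big].$$

By (ii), any notion of generalized solution of (1.3) that can be compared with smooth sub- and supersolutions has at most one solution.

**Theorem 2.7.** *Let $d=d'=1$, $\mu=0$ and $x_0=0$. There exist $T>0$, a function $A\in C^\infty([0,T])$ with $A'>0$ on $(0,T]$, and a continuous function $\sigma$ with $1/2\le\sigma^2\le3/2$, such that:*

*(i) $\sigma$ is smooth for $t>0$ and has, jointly in its three variables and for small $r$, the modulus of continuity*

$$C\,|\log r|^{-1/2}\big(\log|\log r|\big)^{3/2};$$

*(ii) the SDE (1.1)–(1.2) has two weak solutions with different laws;*

*(iii) $\underline{\mathrm v}(0,0)<\overline{\mathrm v}(0,0)$ for $\ell=0$ and some $g\in C^\infty_b$.*

**Theorem 2.8.** *Let $\mathsf a:[0,T]\times\mathbb R^n\to\mathbb S^n$ be bounded, Borel and non-negative. Suppose that, for an admissible modulus $\omega$,*

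$$\mathsf a(t,z)\le\big(1+\omega(|z-z'|)\big)\,\mathsf a(t,z')\qquad\text{whenever }|z-z'|\le1.$$

*Then $dZ_t=\mathsf a(t,Z_t)^{1/2}dW_t$ has a unique weak solution from every initial condition.*

Here the rank and the range of $\mathsf a$ may vary with time in any measurable way. By (2.1) and Theorem 2.7, the exponent $1/2$ is again critical, already for $n=2$.

**Remark 2.9.** We do not decide the case of the exact modulus $|\log r|^{-1/2}$ in Theorem 2.6. We also do not claim that the entropy integral is necessary for every profile $N$. Theorem 2.6 does not give the classical regularity and the Gaussian bounds that [5] obtains under its stronger assumptions. Finally, Theorem 2.4 complements the result of [14] but does not contain it.

## 3 Proofs

We use the following facts from [18, Chapters 6 and 11].

- A martingale problem has a solution if its coefficients are bounded, progressively measurable and continuous in the path. If the coefficients are approximated uniformly, the corresponding solutions are tight and their limit points are solutions.
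- Solutions can be conditioned and concatenated at stopping times.
- A Markovian problem with bounded measurable coefficients is well posed if, near each point, its coefficients agree with those of a well-posed problem. The solution is then strong Markov, and it is Feller if the coefficients are continuous.

### 3.1 An a priori estimate

**Proposition 3.1.** *Let $\Gamma$ be a memory of rank $n$ with $\int_0^T\Gamma_t\Gamma_t^\top dt=\mathrm{Id}$. Let*

$$c(t,z)=\hat a(t)+\sum_k\mathbb E\big[h_k(t,B_kz+G_k)\big].$$

*Here the sum is finite, $\hat a\ge\lambda\,\mathrm{Id}$ is bounded and Borel, the $B_k$ are matrices with $n$ columns, and the $h_k$ are Borel and $\mathbb S^d$-valued with $|h_k|\le\delta_k$. Assume that*

$$\sum_k\delta_k\big(2+\log\det(\mathrm{Id}+B_kB_k^\top)\big)^{1/2}\le\lambda/4.\tag{3.1}$$

*Let $X^\pm$ be continuous martingales with $d\langle X^\pm\rangle_t=a^\pm_tdt$, and set $Z^\pm:=\int_0^\cdot\Gamma\,dX^\pm$. Suppose that $|a^\pm_t-c(t,Z^\pm_t)|\le\eta$ for some $\eta>0$. Then, for every matrix $Q\ge\mathrm{Id}$ and every Borel function $\phi$ with $|\phi|\le1$,*

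$$\big|\mathbb E\phi(Z^+_T+Q^{-1/2}G)-\mathbb E\phi(Z^-_T+Q^{-1/2}G)\big|\le\frac{8\eta}\lambda\big(\log\det Q+\lambda n\big)^{1/2}.$$

*Proof.* Let $\theta$ be an independent fair sign, included in the initial $\sigma$-field, and set $(Z,a):=(Z^\theta,a^\theta)$. For $t\le T$ and $Q>0$, define

$$Y:=Z_t+Q^{-1/2}G,\qquad m(y):=\mathbb E[\theta\,|\,Y=y],\qquad H(t,Q):=\mathbb E[m(Y)^2]\in[0,1].$$

Thus $H$ is Le Cam's divergence between the two laws of $Y$. We abbreviate $m(Y)$ to $m$ and set

$$\zeta:=\Gamma_t^\top Q(Y-Z_t),\qquad D:=\Gamma_t^\top\nabla m(Y),\qquad J:=\mathbb E[\nabla m(Y)\nabla m(Y)^\top].$$

**(i) Derivatives of $H$.** Let $g_Q$ be the density of $Q^{-1/2}G$, and put

$$p(y):=\mathbb E[g_Q(y-Z_t)],\qquad q(y):=\mathbb E[\theta g_Q(y-Z_t)].$$

Then $m=q/p$ and $H=\int q^2/p\,dy$. Differentiating $q/p$ gives

$$\nabla m(Y)=-\mathbb E[(\theta-m)\,Q(Y-Z_t)\,|\,Y].\tag{3.2}$$

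In particular, $\nabla m(Y)$ has moments of all orders.

The derivatives of $q^2/p$ in $q$ and $p$ are $2m$ and $-m^2$, which are bounded. By Itô's formula, $H(\cdot,Q)$ is therefore absolutely continuous, with derivative

$$\dot H(t,Q):=\frac12\,\mathbb E\int\big(2\theta m(y)-m(y)^2\big)\,\mathrm{Tr}\big[\Gamma_ta_t\Gamma_t^\top\nabla^2g_Q(y-Z_t)\big]dy.$$

This expression is continuous in $Q$, and it is bounded by $C|\Gamma_t|^2$ locally uniformly in $Q$. Since $\nabla g_Q(y)=-g_Q(y)Qy$, an integration by parts gives

$$\dot H(t,Q)=\mathbb E[(\theta-m)\,D\cdot a_t\zeta].\tag{3.3}$$

The derivative of $g_Q$ with respect to the covariance $Q^{-1}$ is $\frac12\nabla^2g_Q$. The same computation and (3.2) show that the gradient of $H$ with respect to $Q^{-1}$ is $-J$. Hence $\nabla_QH=Q^{-1}JQ^{-1}$.

**(ii) Penalization.** Put $\varepsilon:=(4\eta/\lambda)^2$ and

$$M(t):=\max_{Q\ge\mathrm{Id}}\big\{H(t,Q)-\varepsilon\log\det Q\big\}.$$

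All maximizers lie in the compact set $\mathcal Q:=\{Q\ge\mathrm{Id}:\log\det Q\le1/\varepsilon\}$. In steps (ii)–(iv), $t$ is fixed and $Q$ is a maximizer.

Let $\Theta:=\varepsilon Q^{-1}-Q^{-1}JQ^{-1}$. Adding non-negative matrices to $Q$ shows that $\Theta\ge0$. Moving $Q$ towards $\mathrm{Id}$ shows that $\mathrm{Tr}[\Theta(Q-\mathrm{Id})]\le0$. It follows that $\Theta(Q-\mathrm{Id})=0$, so that $J=\varepsilon Q-Q\Theta Q=\varepsilon Q-\Theta$. Since $0\le\Theta\le\varepsilon Q^{-1}\le\varepsilon\,\mathrm{Id}$,

$$\varepsilon(Q-\mathrm{Id})\le J\le\varepsilon Q.\tag{3.4}$$

Let $\gamma_1,\dots,\gamma_d$ be the columns of $\Gamma_t$. Set $\tau_i:=\gamma_i^\top Q\gamma_i$ and $\tau:=\sum_i\tau_i=\mathbb E|\zeta|^2$. By (3.4),

$$\varepsilon(\tau-|\Gamma_t|^2)\le\mathbb E|D|^2\le\varepsilon\tau.\tag{3.5}$$

**(iii) The contribution of one term.** Fix $k$ and drop it from the notation. Let $U:=BZ_t+G_k$ and $\kappa:=\log\det(\mathrm{Id}+BB^\top)$. We claim that

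$$\big|\mathbb E[(\theta-m)\,D\cdot h(t,U)\zeta]\big|\le2\delta\,\varepsilon\tau\sqrt{2+\kappa}.\tag{3.6}$$

If $\tau_i=0$, then $\zeta_i=0$ and the index $i$ can be ignored. Otherwise, introduce one more scalar observation and an observable substitute for $\zeta_i$:

$$V_i:=\gamma_i^\top QZ_t+\sqrt{\tau_i}\,G',\qquad\zeta_i':=\gamma_i^\top QY-V_i=\zeta_i-\sqrt{\tau_i}\,G'.$$

Let $m_i:=\mathbb E[\theta\,|\,Y,U,V_i]$. Since $G'$ is centered and independent, we can replace $\zeta_i$ by $\zeta_i'$ in (3.6). Conditioning on $(Y,U,V_i)$ then replaces $\theta$ by $m_i$. The left-hand side of (3.6) is thus

$$\Big|\sum_i\mathbb E\big[(m_i-m)\,(h(t,U)D)_i\,\zeta_i'\big]\Big|\le\delta\sqrt{\varepsilon\tau}\,\Big(\sum_i\mathbb E\big[(m_i-m)^2\zeta_i'^2\big]\Big)^{1/2}.\tag{3.7}$$

Define

$$\Xi:=QY+B^\top U+Q\gamma_iV_i/\tau_i,\qquad Q_i:=Q+B^\top B+Q\gamma_i\gamma_i^\top Q/\tau_i.$$

Given $Z_t=z$, the likelihood of $(Y,U,V_i)$ depends on $z$ only through the factor $\exp(\Xi\cdot z-\frac12z^\top Q_iz)$. Hence $m_i$ is a function of $\Xi$. Moreover, $Q_i^{-1}\Xi$ is the sum of $Z_t$ and of an independent Gaussian vector with covariance $Q_i^{-1}$. Therefore $\mathbb E[m_i^2]=H(t,Q_i)$. Since $Q$ is a maximizer,

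$$\mathbb E[(m_i-m)^2]=H(t,Q_i)-H(t,Q)\le\varepsilon\log\frac{\det Q_i}{\det Q}\le\varepsilon(\kappa+\log2).\tag{3.8}$$

For the last inequality, note that adding $B^\top B$ to $Q\ge\mathrm{Id}$ multiplies the determinant by at most $e^\kappa$. The rank-one term then multiplies it by at most $2$.

The variable $\zeta_i'$ is centered Gaussian with variance $v:=2\tau_i$, and it is independent of $Z_t$. Its covariance with $\Xi$ is $Q\gamma_i-Q\gamma_i=0$, and its covariance with $Y$ is $\gamma_i$. It is thus independent of $(\Xi,\tilde Y)$, where $\tilde Y:=Y-\gamma_i\zeta_i'/v$.

For a bounded smooth function $\varphi$, Gaussian integration by parts and Young's inequality give

$$\mathbb E[\varphi(\zeta_i')^2\zeta_i'^2]\le2v\,\mathbb E[\varphi(\zeta_i')^2]+4v^2\,\mathbb E[\varphi'(\zeta_i')^2].$$

We apply this, conditionally on $(\Xi,\tilde Y)$, to $\varphi(s):=m_i-m(\tilde Y+s\gamma_i/v)$. By (3.4) and (3.8),

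$$\mathbb E\big[(m_i-m)^2\zeta_i'^2\big]\le4\tau_i\,\mathbb E[(m_i-m)^2]+4\gamma_i^\top J\gamma_i\le4\varepsilon\tau_i(2+\kappa).$$

Together with (3.7), this proves (3.6).

**(iv) The derivative at a maximizer.** In (3.3), write $a_t=c(t,Z_t)+(a_t-c(t,Z_t))$, and consider almost any $t$.

- By (3.2) and (3.5), $\hat a$ contributes $-\mathbb E[D\cdot\hat a(t)D]\le-\lambda\varepsilon(\tau-|\Gamma_t|^2)$.
- By (3.6) and (3.1), the terms $h_k$ contribute at most $\lambda\varepsilon\tau/2$.
- The remainder contributes at most $2\eta\sqrt{\varepsilon\tau}\sqrt\tau=\lambda\varepsilon\tau/2$.

The multiples of $\tau$ cancel, and we obtain

$$\dot H(t,Q)\le\lambda\varepsilon|\Gamma_t|^2.\tag{3.9}$$

**(v) Conclusion.** The map $r\mapsto\dot H(r,\cdot)$ belongs to $L^1([0,T];C(\mathcal Q))$, so $M$ is absolutely continuous. If $Q$ is a maximizer at time $t$ and $s<t$, then

$$M(t)-M(s)\le\int_s^t\dot H(r,Q)\,dr.$$

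Letting $s\uparrow t$ at Lebesgue points of this $C(\mathcal Q)$-valued map, and using (3.9), we get $M'(t)\le\lambda\varepsilon|\Gamma_t|^2$ a.e. Since $Z_0=0$, we have $M(0)=0$. Hence $M(T)\le\lambda\varepsilon n$, that is,

$$H(T,Q)\le\varepsilon(\log\det Q+\lambda n)\qquad\text{for all }Q\ge\mathrm{Id}.$$

The quantity to be estimated equals $2|\mathbb E[\theta\phi(Y)]|$, which is at most $2\sqrt{H(T,Q)}$. ∎

### 3.2 Uniqueness for small perturbations

An *atom of amplitude $\delta$* is a pair $(\Gamma,f)$, where $\Gamma$ is a memory of rank $n$ and $f:[0,T]\times\mathbb R^n\to\mathbb S^d$ is Borel, with

$$|f|\le\delta,\qquad\mathbb E|f(t,z+\rho G)-f(t,z)|\le\delta\rho\quad\text{for all }t,z\text{ and }\rho\in(0,1].$$

**Lemma 3.2.** *Let $\hat a$ be as in Proposition 3.1, and let $(\Gamma_k,f_k)_{k\ge0}$ be atoms of amplitudes $\delta_k$. Let $n(K)$ be the dimension of the space spanned by the rows of $\Gamma_0,\dots,\Gamma_K$. Assume that*

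$$\sum_k\delta_k\sqrt{\mathfrak s(\Gamma_k)}\le\frac\lambda{40},\qquad\lim_{K\to\infty}\sqrt{n(K)}\sum_{k>K}\delta_k=0.$$

*Then all continuous martingales $X$ such that $X_0=0$ and*

$$\frac{d\langle X\rangle_t}{dt}=\hat a(t)+\sum_kf_k\Big(t,\int_0^t\Gamma_k\,dX\Big)$$

*have the same law.*

*Proof.* Let $P_\rho f(t,z):=\mathbb Ef(t,z+\rho G)$ and $\rho_j:=2^{-j}$. Telescoping $P_{\rho_j}f_k$ gives the uniformly convergent series

$$f_k=\sum_{j\ge0}P_{\rho_j}h_{kj},\qquad h_{k0}:=f_k,\qquad h_{kj}:=f_k-P_{\sqrt3\rho_j}f_k\quad(j\ge1),$$

with $|h_{kj}|\le2^{1-j}\delta_k$. Let $\Sigma_k:=\int_0^T\Gamma_k\Gamma_k^\top dt$. By Hadamard's inequality, $\log\det(\mathrm{Id}+4^j\Sigma_k)\le2(j+1)\mathfrak s(\Gamma_k)$. Since $\sum_j2^{1-j}\sqrt{2j+4}<10$,

$$\sum_{k,j}2^{1-j}\delta_k\big(2+\log\det(\mathrm{Id}+4^j\Sigma_k)\big)^{1/2}\le\lambda/4.\tag{3.10}$$

Let $X^\pm$ be two martingales as in the statement, and let $\Gamma^*$ be any memory with $n^*$ orthonormal rows. Complete these rows into an orthonormal basis of the space that they span with the rows of $\Gamma_0,\dots,\Gamma_K$. This gives a memory $\Gamma$ of rank at most $n^*+n(K)$. For $k\le K$, we have $\Gamma_k=M_k\Gamma$ with $M_kM_k^\top=\Sigma_k$.

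Keep the terms with $k\le K$ and $j\le j_K$. We choose $j_K$ so large that the omitted terms are bounded by a number $\eta_K>0$ with $\eta_K\sqrt{1+n(K)}\to0$. By (3.10), Proposition 3.1 applies, with the matrices $M_k/\rho_j$ and the functions $h_{kj}(t,\rho_j\,\cdot)$.

Fix $\rho\in(0,1]$ and take $Q=\mathrm{diag}(\rho^{-2}\mathrm{Id}_{n^*},\mathrm{Id})$. Letting $K\to\infty$, we find that the two vectors $\int_0^T\Gamma^*dX^\pm+\rho G$ have the same law. The same then holds without $\rho G$. Since $\Gamma^*$ is arbitrary, $X^+$ and $X^-$ have the same finite-dimensional distributions. ∎

### 3.3 Two ways of recording a signal

The next two lemmas serve for the counterexamples. In both, a small change of the variance is recorded in about $L$ digits of the terminal position. The first one records a sign with high confidence.

**Lemma 3.3.** *There are a constant $C$ and, for each integer $L\ge1$, smooth functions $F_L:\mathbb R\to\mathbb R$ and $\psi_L:\mathbb R^2\to[-1,1]$ with the following properties. They are $e^{CL}$-Lipschitz, and $\psi_L(t,\cdot)=0$ for $t\notin(0,1)$. If $\xi$ is a continuous martingale with*

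$$d\langle\xi\rangle_t=\big(1+w_t\,\psi_L(t,\xi_t)\big)dt,$$

*where $w$ is progressively measurable and $|w|\le1/4$, then, for $\varsigma=\pm1$ and $0<\epsilon\le1/4$,*

$$\mathbb P\big[w\equiv\varsigma\epsilon\text{ on }[0,1],\ \ \varsigma F_L(\xi_1)<2\big]\le\frac C{\epsilon^2L}.$$

*Proof.* Fix a non-zero $\chi\in C_c^\infty((1,2);[0,1])$ and a large number $q\ge2$. With $y_j:=q^{2j}(1-t)$, set

$$u(t,x):=\sum_{j=1}^Le^{-y_j/2}\cos(q^jx),\qquad F_L:=u(1,\cdot),\qquad\psi_L(t,x):=-\sum_{j=1}^L\chi(y_j)\cos(q^jx).$$

The terms of $\psi_L$ have disjoint supports in time. Since $\partial_tu+\frac12\partial_x^2u=0$,

$$F_L(\xi_1)=u(0,\xi_0)+\int_0^1\partial_xu\,d\xi+\frac12\int_0^1w_t\,(\psi_L\partial_x^2u)(t,\xi_t)\,dt.$$

Here $|u(0,\cdot)|\le1$ and $\int_0^1\|\partial_xu(t,\cdot)\|^2dt\le2\sum_{j,l}q^{-|j-l|}\le6L$.

Write $\int_0^1\psi_L\partial_x^2u\,dt=\sum_jJ_j$, according to the terms of $\psi_L$. Using $y_j$ as the variable of integration,

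$$\Big|J_j-\int_1^2\chi(y_j)e^{-y_j/2}\cos^2(q^j\xi_t)\,dy_j\Big|\le\sum_{l\in\mathbb Z\setminus\{0\}}q^{2l}e^{-q^{2l}/2}.$$

The right-hand side tends to $0$ as $q\to\infty$.

Let $s_j:=1-3q^{-2j}$ and $\varphi(t):=\mathbb E[\cos(2q^j\xi_t)\,|\,\mathcal F_{s_j}]$. Itô's formula gives $|\varphi'+2q^{2j}\varphi|\le q^{2j}/2$. Hence $|\varphi|\le e^{-2}+1/4<1/2$ when $y_j\le2$, and the conditional mean of $\cos^2(q^j\xi_t)$ is then at least $1/4$. We can thus fix $q$ so that $\mathbb E[J_j\,|\,\mathcal F_{s_j}]\ge c_0$ for a constant $c_0>0$.

The $J_j$ are uniformly bounded, and $J_j$ is $\mathcal F_{s_{j+1}}$-measurable. Therefore $\sum_j(J_j-\mathbb E[J_j|\mathcal F_{s_j}])$ has variance at most $CL$. On $\{w\equiv\varsigma\epsilon\}$, we obtain

$$\varsigma F_L(\xi_1)\ge c_0\epsilon L/2-|\Upsilon|,\qquad\text{with }\mathbb E[\Upsilon^2]\le CL.$$

If $\epsilon L\ge8/c_0$, Chebyshev's inequality concludes. Otherwise $\epsilon^2L\le8/c_0$ and the claim is trivial. ∎

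The second lemma amplifies a weak signal by a factor of order $\sqrt L$, with a response that is linear up to an exponentially small error.

**Lemma 3.4.** *There are constants $c_1,C>0$ and, for each integer $L\ge1$, smooth functions $\Phi_L(x)$ and $\Psi_L(t,x,w)$, defined for $t\le1$, $x\in\mathbb R$ and $|w|\le L^{-1/2}$, such that $\Psi_L=0$ for $t\le0$ and*

$$|\Phi_L|\le4,\qquad|\Psi_L|\le|w|/2,\qquad|\partial_w\Psi_L|\le C,\qquad|\Phi_L'|+|\partial_x\Psi_L|\le e^{CL}.$$

*If $K\ge1$, $w$ is constant, and $d\xi_t=(1+\Psi_L(t,\xi_t,w))^{1/2}dW_t$ on $[-2K,1]$, then, for every starting point,*

$$\big|\mathbb E\Phi_L(\xi_1)-c_1\sqrt L\,w\big|\le Ce^{-K}.$$

*Proof.* We work on $\mathbb R/2\pi\mathbb Z$, and $\langle\cdot\rangle$ denotes the average. Consider the Riesz products

$$\Pi_l(x):=\prod_{j=1}^l\big(1+\mathrm iL^{-1/2}\cos(4^jx)\big),\qquad0\le l\le L.$$

They satisfy $|\Pi_l|\le\sqrt e$. The increments

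$$\Delta_j:=\mathrm{Im}(\Pi_j-\Pi_{j-1})=L^{-1/2}\cos(4^jx)\,\mathrm{Re}\,\Pi_{j-1}$$

are bounded by $2L^{-1/2}$, and their frequencies lie between $\frac234^j$ and $\frac434^j$ in absolute value. The function $\rho_*:=\mathrm{Im}\,\Pi_L$ has mean zero, and its coefficient on each $\cos(4^jx)$, $1\le j\le L$, is $L^{-1/2}$. Hence $\langle\rho_*^2\rangle\ge1/2$. We set $\Phi_L:=\rho_*/\langle\rho_*^2\rangle$.

Let $\chi$ be a smooth function with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\chi_j(t):=\chi(16^j(1-t))$ and

$$\rho:=\sum_{j=1}^L\chi_j(t)\,e^{-\frac{1-t}2\partial_x^2}\Delta_j,\qquad\psi:=2\sum_{j=1}^L\chi_j'(t)\,\partial_x^{-2}e^{-\frac{1-t}2\partial_x^2}\Delta_j.$$

Both functions vanish for $t\le0$. Moreover, $\rho(1,\cdot)=\rho_*$ and $\partial_t\rho=\frac12\partial_x^2(\rho+\psi)$.

We use Bernstein's inequalities. If the frequencies of $f$ lie in the above range, then $\|\partial_x^2f\|\le2\cdot16^j\|f\|$ and $\|\partial_x^{-2}f\|\le C16^{-j}\|f\|$. On the support of $\chi_j$, the first one gives

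$$\big\|e^{-\frac{1-t}2\partial_x^2}\Delta_j-\Delta_j\big\|\le C16^j(1-t)L^{-1/2}.$$

At any time, the $\chi_j$ equal $1$ up to some index $l$ and vanish after $l+1$. Therefore $|\rho-\mathrm{Im}\,\Pi_l|\le CL^{-1/2}$, so that $|\rho|\le C$. The second inequality gives $|\psi|\le CL^{-1/2}$.

With $s:=c_1\sqrt L\,w$, define $\Psi_L:=s\psi/(1+s\rho)$. The stated bounds hold if $c_1$ is small enough. The density $p:=1+s\rho$ solves

$$\partial_tp=\tfrac12\partial_x^2\big((1+\Psi_L)p\big),\qquad p(0,\cdot)=1.$$

The coefficient is smooth and elliptic, so this equation determines the law of $\xi_t$ modulo $2\pi$. If $\xi_0$ is uniform modulo $2\pi$, we get $\mathbb E\Phi_L(\xi_1)=\langle\Phi_L(1+s\rho_*)\rangle=s$. Finally, $\xi$ is a Brownian motion on $[-2K,0]$, so the law of $\xi_0$ modulo $2\pi$ is within $Ce^{-K}$ of the uniform law in total variation. ∎

### 3.4 Proofs of Theorems 2.4–2.8

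**Proof of Theorem 2.4.** By Girsanov's theorem, we can assume that $\bar\mu=0$. Since every $N_R(\varepsilon)$ is finite, $\bar a_t$ is continuous on $\Omega$, and a solution exists. To prove uniqueness, fix $R>0$.

*(i) Decomposition into atoms.* For $k\ge0$, choose a memory $\Gamma_k$ as in Definition 2.2 for $\varepsilon_k:=2^{-k}/d$, with rank $n_k$ and size $\mathfrak s_k\le N_R(\varepsilon_k)+1$. Write $Z^k:=Z^{\Gamma_k}$. Since $N_R$ is monotone,

$$\sum_k2^{-k}\sqrt{\mathfrak s_k}<\infty.\tag{3.11}$$

The set $\Omega_R$ is convex and $Z^k_t$ is linear. Subdividing a segment gives, on $\Omega_R$,

$$|\bar a_t(\mathrm x)-\bar a_t(\mathrm x')|\le\varepsilon_k\big(1+n_k^{-1/2}|Z^k_t(\mathrm x)-Z^k_t(\mathrm x')|\big).$$

Consider the matrix with entries

$$\inf_{\mathrm x\in\Omega_R}\big\{\bar a^{ij}_t(\mathrm x)+\varepsilon_kn_k^{-1/2}|z-Z^k_t(\mathrm x)|\big\},$$

and let $c_k(t,z)$ be its projection on the convex set $\{\lambda\,\mathrm{Id}\le\cdot\le\Lambda\,\mathrm{Id}\}$. The infimum can be taken over a countable dense set, so $c_k$ is Borel. It is $2^{-k}n_k^{-1/2}$-Lipschitz in $z$, and

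$$|c_k(t,Z^k_t(\mathrm x))-\bar a_t(\mathrm x)|\le2^{-k}\qquad\text{on }\Omega_R.$$

Let $[\,\cdot\,]_\delta$ denote the projection on the centered ball of radius $\delta$ in $\mathbb S^d$. Set

$$f_k(t,z,z'):=\big[c_{k+1}(t,z')-c_k(t,z)\big]_{2^{1-k}}.$$

With the memory obtained by stacking $\Gamma_k$ and $\Gamma_{k+1}$, this is an atom of amplitude $2^{1-k}$. The projection is inactive along paths of $\Omega_R$. Fix $K$ such that

$$\sum_{k\ge K}2^{1-k}\sqrt{\mathfrak s_k+\mathfrak s_{k+1}}\le\lambda/80.$$

For $y\in\mathbb R^{n_K}$ and $r\in(0,1]$, set

$$f^y(t,z):=\big[c_K(t,rz)-c_K(t,y)\big]_{2^{-K}r}.$$

Then $(\Gamma_K/r,f^y)$ is an atom of amplitude $2^{-K}r$, and $\mathfrak s(\Gamma_K/r)\le\mathfrak s_K+n_K\log(1/r)$. Fix $r$ so small that $2^{-K}r\sqrt{\mathfrak s(\Gamma_K/r)}\le\lambda/80$. Define

$$a^y_t(\mathrm x):=c_K(t,y)+f^y\big(t,Z^K_t(\mathrm x)/r\big)+\sum_{k\ge K}f_k\big(t,Z^k_t(\mathrm x),Z^{k+1}_t(\mathrm x)\big).$$

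This coefficient is bounded, uniformly elliptic and continuous in $\mathrm x$. It equals $\bar a_t(\mathrm x)$ whenever $\mathrm x(t\wedge\cdot)\in\Omega_R$ and $|Z^K_t(\mathrm x)-y|\le r$.

*(ii) The local problem is well posed.* The martingale problem for $a^y$ has a solution from every initial time $s$ and initial path. Translating the argument of an atom gives an atom, and restricting a memory to $[s,T]$ decreases its size. Moreover, by (3.11),

$$2^{-l}\Big(\sum_{k\le l+1}n_k\Big)^{1/2}\le\sum_{k\le l+1}2^{k-l}\,2^{-k}\sqrt{\mathfrak s_k}\longrightarrow0\qquad\text{as }l\to\infty.$$

Lemma 3.2 therefore applies on $[s,T]$, and the solution is unique. By tightness it depends continuously, hence measurably, on the initial condition.

*(iii) Localization.* Let $\mathbb P$ and $\mathbb P'$ be two solutions for $\bar a$. Define $\tau^R:=T\wedge\inf\{t:|X_t-x_0|\ge R\}$, $\tau_0:=0$ and

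$$\tau_{j+1}:=\tau^R\wedge\inf\{t\ge\tau_j:|Z^K_t-Z^K_{\tau_j}|\ge r\}.$$

Suppose that $\mathbb P=\mathbb P'$ on $\mathcal F_{\tau_j}$. Their conditional laws given $\mathcal F_{\tau_j}$ solve, until $\tau_{j+1}$, the martingale problem for $a^y$ with $y=Z^K_{\tau_j}$. Continue both after $\tau_{j+1}$ by the solution of that problem. By (ii), the two resulting laws are equal. Hence $\mathbb P=\mathbb P'$ on $\mathcal F_{\tau_{j+1}}$.

Since $Z^K$ has continuous paths, $\tau_j=\tau^R$ for $j$ large enough, depending on the path. Thus $\mathbb P=\mathbb P'$ on $\mathcal F_{\tau^R}$, and we let $R\to\infty$. ∎

**Proof of Theorem 2.5.** *(i) Construction.* With $c_1$ from Lemma 3.4, set

$$L_k:=\big\lceil(4/c_1)^2\,4^kk^{-2}\big\rceil,\qquad n_K:=\big\lceil4^KK^{-3}\big\rceil,\qquad k_K:=\lceil\log_2K\rceil.$$

Let $K_0$ be large and $T:=2^{-K_0}$. For $K\ge K_0$, *stage $K$* is the interval $[2^{-K-1},2^{-K})$, so stage $K+1$ precedes stage $K$. We divide it into $n_K$ rounds. Each round consists of one slot for each level $k=K,K-1,\dots,k_K$, in this order, followed by a measuring slot.

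A slot of level $k$ in stage $K$ is parametrized affinely by $u\in[-2K,1]$. Let $\gamma^k:=(du/dt)^{1/2}$ on the slots of level $k$, and $\gamma^k:=0$ elsewhere. Level $k$ occurs only in stages $K\le2^k$. Hence $\gamma^k$ is a step function, and $\log(e+\|\gamma^k\|_{L^2})\le C2^k\le CL_k$. The *register* $R^k_t:=\int_0^t\gamma^kd\mathrm x$ moves only during slots of level $k$.

Let $\Delta_{K,i}$ be the increment of $\mathrm x$ over the $i$-th measuring slot of stage $K$, divided by the square root of the length of the slot. Let $b_K$ be the projection on $[-1,1]$ of

$$n_K^{-1/2}\sum_{i\le n_K}(\Delta_{K,i}^2-1).$$

This is a $C$-Lipschitz function of $(\Delta_{K,i})_i$ for the Euclidean norm, with $C$ independent of $K$. During stage $K$, define

$$w_{K+1}:=2^{-K}b_{K+1},\qquad w_k:=w_{k+1}+2^{-k}\Phi_{L_k}(R^k_t)\quad(k_K\le k\le K).$$

Then $|w_{k+1}|\le5\cdot2^{-k}\le L_k^{-1/2}$ if $K_0$ is large. We set

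$$\bar a_t:=\begin{cases}1+\Psi_{L_k}(u,R^k_t,w_{k+1})&\text{on slots of level }k,\\1+w_{k_K}&\text{on measuring slots,}\end{cases}$$

and $\bar a_0:=\bar a_T:=1$. This coefficient is continuous in the path, and $|\bar a_t-1|\le C/K$ in stage $K$.

*(ii) The entropy bound.* Let $j$ be large. Consider the memory that produces $8^je^{CL_k}R^k$ for $k\le j$, and $8^j\Delta_{K,i}$ for $K\le j$ and $i\le n_K$. Its rank $n$ is at most $4^j$. Its size is at most

$$C\sum_{k\le j}(j+L_k)+Cj\sum_{K\le j}n_K\le C4^jj^{-2}.$$

If its values on two paths are within $\sqrt n$ of each other, then the registers $R^k$, $k\le j$, are within $4^{-j}e^{-CL_k}$, and the $b_K$, $K\le j$, are within $C2^{-j}$. The remaining terms of each $w_k$ add up to at most $C2^{-j}$, and $|\Psi_{L_k}|\le C2^{-j}$ for $k>j$. By the Lipschitz bounds of Lemma 3.4, the two values of $\bar a_t$ are within $C2^{-j}$. Thus $N_R(C2^{-j})\le C4^jj^{-2}$ for all $R$.

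*(iii) Two solutions.* Fix $\varsigma=\pm1$ and $m>K_0$. Modify $\bar a$ by setting it equal to $1$ before stage $m$ and by replacing $b_{m+1}$ with $\varsigma$. The modified equation is Lipschitz, and we consider its solution.

Let $K_0\le K\le m$. During a slot of level $k$, the signal $w_{k+1}$ is constant, and $R^k$ solves the equation of Lemma 3.4 in the time variable $u$. Given the past at the beginning of the slot, the value of $w_k$ at its end therefore has mean

$$\mathsf g_kw_{k+1}+O(2^{-k}e^{-K}),\qquad\mathsf g_k:=1+c_12^{-k}\sqrt{L_k}\ge1+4/k.$$

This value is unchanged until the end of the round. The total gain $\mathsf G_K:=\prod_{k=k_K}^K\mathsf g_k$ satisfies $\mathsf G_K\ge C^{-1}(K/k_K)^4\ge K^3$. Given the past at the beginning of round $i$, the variable $\Delta_{K,i}^2-1$ has mean

$$\mathsf G_K\big(2^{-K}b_{K+1}+O(e^{-K})\big),$$

and its variance is bounded. On $\{b_{K+1}=\varsigma\}$, it follows that

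$$\varsigma\,n_K^{-1/2}\sum_i(\Delta_{K,i}^2-1)\ge\tfrac12K^{3/2}-|\Upsilon|,\qquad\text{with }\mathbb E[\Upsilon^2]\le C.$$

Hence $\mathbb P[b_{K+1}=\varsigma,\ b_K\ne\varsigma]\le CK^{-3}$. Summing over $K$, we get $\varsigma\,\mathbb E[b_{K_0}]\ge1/2$ if $K_0$ is large, uniformly in $m$.

As $m\to\infty$, the modified coefficients converge uniformly to $\bar a$. Limit points are solutions of (1.1), and $b_{K_0}$ is a bounded continuous functional. The two values of $\varsigma$ thus give different laws. ∎

**Proof of Theorem 2.6.** *(i)* By (2.1), on $\Omega_R$ the memory $C\Gamma^A/r$ determines $(\mathrm x(t),I_t(\mathrm x))$ within $r$, if $C$ is large enough. These pairs stay in a bounded set, on which $a_t$ has an admissible modulus $\omega$. Hence $N_R(\varepsilon)\le C2^j$ whenever $\varepsilon\ge\omega(r_j)$. By (2.2),

$$\int_0^1\sqrt{N_R(\varepsilon)}\,d\varepsilon\le C+C\sum_j2^{(j+1)/2}\omega(r_j)<\infty,$$

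and Theorem 2.4 applies. Other initial conditions are treated by shifting the coefficients.

*(ii)* In the coordinates (2.1), the generator is

$$\mathcal L\phi:=\partial_t\phi+(\Gamma^A\mu)\cdot\nabla\phi+\tfrac12\mathrm{Tr}\big[\Gamma^Aa(\Gamma^A)^\top\nabla^2\phi\big].$$

Its coefficients are bounded and continuous. Under any solution of its martingale problem, the second component has differential $A_tdX_t$, so the solution corresponds to a solution of (1.1)–(1.2). The martingale problem is thus well posed by (i), which gives the Markov and Feller properties.

Denote the expectation in the statement by $v$. Itô's formula gives $\underline{\mathrm v}(s,\mathrm x)\le v\le\overline{\mathrm v}(s,\mathrm x)$. For the reverse inequalities, we use convex duality as in [11]. Let $z:=z_s(\mathrm x)$. For bounded continuous $(\ell',g')$, written in the coordinates (2.1), define

$$\mathsf p(\ell',g'):=\inf\big\{\phi(s,z):\ \phi\in C^{1,2}_b,\ \mathcal L\phi+\ell'\le0\text{ on }[s,T],\ \phi(T,\cdot)\ge g'\big\}.$$

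This functional is finite and sublinear, and $\overline{\mathrm v}(s,\mathrm x)\le\mathsf p(\ell,g)$. By the Hahn–Banach theorem, there is a linear functional $\mathcal I\le\mathsf p$ with $\mathcal I(\ell,g)=\mathsf p(\ell,g)$. It is positive, and

$$\mathcal I\big(-\mathcal L\phi,\phi(T,\cdot)\big)=\phi(s,z)\qquad\text{for all }\phi\in C^{1,2}_b.\tag{3.12}$$

Let $\chi\ge0$ be smooth, equal to $0$ near the origin and to $1$ outside the unit ball, and let $\chi_R:=\chi((\cdot-z)/R)$. Taking $\phi=(1+T-t)\chi_R$ in (3.12) gives $\mathcal I(\chi_R,\chi_R)=O(1/R)$. Hence $\mathcal I$ is represented by a pair of finite measures. Taking for $\phi$ a function of time shows that they are of the form $(\nu_t\,dt,\nu_T)$, with probability measures $\nu_t$.

By (3.12), $(\nu_t)$ solves the Fokker–Planck equation of $\mathcal L$, starting from $\delta_z$ and ending at $\nu_T$. For bounded coefficients, every probability solution of this equation has a narrowly continuous version, which is the flow of marginals of a solution of the martingale problem [19, Section 2.1]. By uniqueness, $\mathsf p(\ell,g)=\mathcal I(\ell,g)=v$. The argument for $\underline{\mathrm v}$ is symmetric. ∎

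**Proof of Theorem 2.7.** *(i) Construction.* We use the functions of Lemma 3.3, with

$$t_k:=4^{-k},\qquad L_k:=4^k,\qquad\epsilon_k:=k2^{-k},\qquad v_k:=e^{-kL_k},\qquad h_k:=e^{-4C_1L_k}.$$

Here $C_1\ge1$ is such that $x\mapsto F_{L_k}(2^kx)$ is $e^{C_1L_k}$-Lipschitz for all $k$. Let $k_0$ be large and $T:=4t_{k_0}$. Let $S$ be a smooth non-decreasing function, equal to $0$ on $\mathbb R_-$ and to $1$ on $[1,\infty)$. Let $\varphi:\mathbb R\to[-1,1]$ be smooth and equal to the sign function outside $(-1,1)$. Define

$$A_t:=e^{-1/t^2}+\sum_{k\ge k_0}v_kS\Big(\frac{t-2t_k}{h_k}\Big),\qquad b_k(i):=\varphi\big(F_{L_k}(2^ki/v_k)\big),$$

$$\sigma_t^2(x,i):=1+\sum_{k\ge k_0}\epsilon_k\,b_{k+1}(i)\,\psi_{L_k}\Big(\frac{t-t_k}{t_k},2^kx\Big).$$

On $[t_k,2t_k]$, the sign $b_{k+1}(I)$ is recorded in the digits of $X$. Just after $2t_k$, these digits are copied into $I$, where $b_k$ reads them.

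The function $A$ is smooth, since $\sum_kv_kh_k^{-p}<\infty$ for all $p$, and $A'>0$ on $(0,T]$. The $k$-th term of $\sigma^2$ is supported in $[t_k,2t_k]$, is bounded by $\epsilon_k$, and is $\exp(Ck4^k)$-Lipschitz. The time supports are disjoint, so $\sigma^2$ has the modulus

$$2\sup_k\min\{2\epsilon_k,\ r\exp(Ck4^k)\}.$$

The indices with $Ck4^k\le\frac12|\log r|$ contribute at most $2\sqrt r$. Among the others, $\epsilon_k=k^{3/2}(k4^k)^{-1/2}$ is largest for the first one, which is at most $C\log|\log r|$. This proves (i).

*(ii) Two solutions.* Fix $\varsigma=\pm1$ and $m>k_0$. In $\sigma^2$, remove the terms $k>m$ and replace $b_{m+1}$ by $\varsigma$. Let $(X,I)$ solve the resulting Lipschitz equation. For $k_0\le k\le m$, let

$$E_k:=\big\{b_k(I_t)=\varsigma\ \text{ for all }t\in[4t_k,8t_k]\cap[0,T]\big\},$$

and let $E_{m+1}$ be the whole space.

Apply Lemma 3.3 to $\xi_s:=2^kX_{t_k(1+s)}$. On $E_{k+1}$, its signal is constantly equal to $\varsigma\epsilon_k$. Since $\epsilon_k^2L_k=k^2$,

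$$\mathbb P\big[E_{k+1},\ \varsigma F_{L_k}(2^kX_{2t_k})<2\big]\le Ck^{-2}.\tag{3.13}$$

Apart from its $k$-th step, $dA$ has mass at most $\exp(-16^k/64)+\sum_{j>k}v_j\le v_kh_k$ on $[0,8t_k]$. For the times $t$ that appear in $E_k$, we thus have

$$\big|I_t/v_k-X_{2t_k}\big|\le\sup_{0\le s\le h_k}|X_{2t_k+s}-X_{2t_k}|+h_k\|X\|.$$

The right-hand side has mean at most $C\sqrt{h_k}$. Outside an event of probability $Ce^{-C_1L_k}$, it is therefore at most $e^{-C_1L_k}$. In that case $F_{L_k}(2^kI_t/v_k)$ is within $1$ of $F_{L_k}(2^kX_{2t_k})$.

With (3.13), this gives $\mathbb P[E_{k+1}\setminus E_k]\le Ck^{-2}$. Hence $\mathbb P[E_{k_0}]\ge3/4$ if $k_0$ is large, and

$$\varsigma\,\mathbb E[b_{k_0}(I_T)]\ge1/2.$$

As $m\to\infty$, the coefficients converge uniformly to $\sigma$. Limit points are solutions of (1.1)–(1.2) and satisfy the same inequality. This proves (ii).

*(iii)* Take $g(x,i):=b_{k_0}(i)$. Itô's formula, applied under each of the two solutions, gives $\underline{\mathrm v}(0,0)\le-1/2$ and $\overline{\mathrm v}(0,0)\ge1/2$. ∎

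**Proof of Theorem 2.8.** Fix $z_0$ and a small $\rho\in(0,1/2)$, and let $\pi$ be the projection on the closed ball of center $z_0$ and radius $\rho$. By localization, it suffices to treat the coefficient $\mathsf a(t,\pi z)$. It is continuous in $z$, so solutions exist.

Let $\Gamma_t:=\mathsf a(t,z_0)^{1/2}$, let $\Gamma_t^+$ be its pseudo-inverse, and set

$$c(t,z):=\mathrm{Id}+\Gamma_t^+\big(\mathsf a(t,\pi z)-\mathsf a(t,z_0)\big)\Gamma_t^+.$$

The matrices $\mathsf a(t,\pi z)$ and $\Gamma_t$ have the same range, so $\Gamma_tc(t,z)\Gamma_t=\mathsf a(t,\pi z)$. By assumption, $c(t,\cdot)$ has the modulus $C\omega_\rho$, where $\omega_\rho(r):=\omega(r\wedge2\rho)$. Also $c(t,z_0)=\mathrm{Id}$. On an extension of the probability space, a solution starting from $(s,z)$ can be written

$$Z=z+\int_s^\cdot\Gamma\,dX,$$

where $X$ is a continuous martingale with $d\langle X\rangle_t=c(t,Z_t)dt$.

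Let $c_j$ be the mollification of $c$ in space at scale $r_j$, and set $c_{-1}:=\mathrm{Id}$ and $r_{-1}:=1$. Then $c=\mathrm{Id}+\sum_{j\ge0}(c_j-c_{j-1})$. The pair

$$\big(\Gamma/r_j,\ (c_j-c_{j-1})(t,z+r_j\,\cdot)\big)$$

is an atom of amplitude $C\omega_\rho(r_{j-1})$, and $\mathfrak s(\Gamma/r_j)\le C2^j$. The rows of all these memories span a space of dimension at most $n$. By (2.2) and dominated convergence,

$$\sum_j2^{j/2}\omega_\rho(r_{j-1})\longrightarrow0\qquad\text{as }\rho\to0.$$

For $\rho$ small enough, Lemma 3.2 with $\hat a=\mathrm{Id}$ determines the law of $X$, and hence that of $Z$. ∎
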